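\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\hpo}{H^p(\Omega)}
\newcommand{\hprn}{H^p(\mathbb{R}^n)}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Regularity domains for Hardy spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the Green operator of the Dirichlet Laplacian on an open set $\Omega\subset\rn$. For $0<p<1$, and with no regularity assumption on the boundary, we prove that $\nabla^2G$ is bounded on the Hardy space $\hpo$ if and only if harmonic measure decays with an exponent larger than $n(\frac1p-1)$. This holds for some $p<1$ exactly when $\Omega^c$ satisfies the capacity density condition, and for $\frac45<p<1$ on every simply connected plane domain. For chord-arc domains, in particular for Lipschitz domains, boundedness on $H^1(\Omega)$ is equivalent to a Carleson condition on the first power of the $\beta$-numbers of the boundary. A power decay of these numbers characterizes boundedness on $L^p(\Omega)$ for some $p>1$.
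\end{abstract}
\maketitle

\section{Introduction}

There are two basic questions about a function space on an open set $\Omega\subset\rn$. One is whether its elements extend to $\rn$, and the other is whether the estimates which make the space useful in $\rn$ survive on $\Omega$. For the Hardy spaces $\hpo$ of Miyachi \cite{Mi}, the first question was answered by Shaabani \cite{Sh}. This paper is about the second one. If $u=Gf$ solves
\[
-\Delta u=f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\]
for which $\Omega$ does $f\in\hpo$ imply $\nabla^2u\in\hpo$? We call such sets regularity domains for $H^p$.

The problem goes back to Chang, Krantz and Stein \cite{CKS}, who proved the estimate on smooth bounded domains for $\frac n{n+1}<p\le1$ and asked how much smoothness is needed (see also \cite{CDS}). Convex and semiconvex domains were treated in \cite{Ad,Fr,DHMMY}. Mayboroda and Mitrea \cite{MM} showed that a bounded Lipschitz domain is a regularity domain when $p<1$ is close enough to $1$. For $p>1$ this is false by an example of Dahlberg \cite{Da}, and Jerison and Kenig \cite{JK95} found a $C^1$ domain and a smooth $f$ with $\nabla^2u\notin L^1$. For $p>1$ and small Lipschitz constants there is a sharp theory in terms of Sobolev multipliers \cite{MS}.

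Our main result is Theorem \ref{main}. For $p<1$ it characterizes the regularity domains among all open sets (in the plane we assume that the Green function exists and vanishes at infinity). It turns out that smoothness and rectifiability play no role there, and only the thickness of the complement matters. For $p=1$ the theorem gives a geometric characterization among chord-arc domains, and it also identifies the chord-arc domains on which the estimate holds for some $p>1$. As far as we know, these characterizations are new even for Lipschitz domains. We do not treat $p\ge1$ outside the chord-arc class, the exact range of exponents $p>1$, or the Neumann problem.

The proof for $p<1$ starts from an extension operator. If $u$ is continued by zero, then $-\Delta u$ is an extension of $f$ to $\rn$, in which the missing cancellation is supplied by harmonic measure. In \cite{Sh} the same job is done by Dirac masses. Since measures are admissible in $H^p$ for $p<1$, this extension is bounded as soon as harmonic measure has small tails, and the Riesz transforms then control $\nabla^2u$. For the converse we must bound $\nabla^2u$ from below without knowing anything about the boundary. We do this by touching the Green function from above with saddle-shaped functions, a variant of the Alexandrov--Bakelman--Pucci method as used by Savin \cite{Sa}.

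When $p\ge1$ the shape of the boundary becomes visible. We reflect the Green function across the planes which best approximate the boundary and run a Campanato-type iteration, whose errors are linear in the $\beta$-numbers of Jones \cite{Jo} and David and Semmes \cite{DS}. A quadratic comparison between these numbers and the Hessian of the Green function was obtained by Azzam \cite{Az}; the estimates needed here are of first order.

\section{Notation and Definitions}

Throughout, $n\ge2$, $\Omega$ is a nonempty proper open subset of $\rn$, and $d(x)=\dist(x,\Omega^c)$. Balls are open, $\nabla^2$ is the Hessian, and $L^\infty_c(\Omega)$ is the space of bounded functions with compact support in $\Omega$. The constants in $\lesssim$, $\gtrsim$ and $\approx$ may depend on $n$, $p$, $\Omega$ and on exponents that have been fixed, but never on functions, points or radii. For $0<p\le1$ we put
\[
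\alpha=n\Big(\frac1p-1\Big).
\]

Fix a nonnegative radial $\varphi\in C_0^\infty(B(0,\frac1{10}))$ with $\int\varphi=1$, and let $\varphi_t(x)=t^{-n}\varphi(x/t)$. For distributions on $\rn$ and on $\Omega$, respectively, set
\[
Mf(x)=\sup_{t>0}|f*\varphi_t(x)|,\qquad M_\Omega f(x)=\sup_{0<t<d(x)}|f*\varphi_t(x)|.
\]

\begin{definition}
For $0<p\le1$, the spaces $\hprn$ and $\hpo$ are defined by the quasi-norms $\|Mf\|_{L^p(\rn)}$ and $\|M_\Omega f\|_{L^p(\Omega)}$. For $p>1$ we set $\hpo=L^p(\Omega)$.
\end{definition}

These spaces do not depend on $\varphi$ \cite{Mi,St}. Restriction maps $\hprn$ boundedly into $\hpo$, and $|f|\le M_\Omega f$ a.e.\ if $f$ is locally integrable. The papers \cite{CKS,MM} work with spaces of restrictions, and the next result shows that in the cases of interest this makes no difference.

\begin{theorem}[Shaabani \cite{Sh}]\label{ext}
Let $0<p\le1$. If $\alpha$ is not an integer, then $\hpo=\hprn|_\Omega$ for every $\Omega$, with equivalent quasi-norms. For $p=1$ this equality holds if and only if there are $A>1$ and $c>0$ such that
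\begin{equation}\label{thick}
|\Omega^c\cap B(x,Ad(x))|\ge c\,d(x)^n,\qquad x\in\Omega.
\end{equation}
\end{theorem}

Let $\frac n{n+1}<p\le1$. By an \emph{atom} we mean a function $a$ supported in $\overline B(y,r)$, where $y\in\Omega$ and $0<r\le d(y)/8$, such that $\|a\|_\infty\le r^{-n/p}$ and either $r=d(y)/8$ or $\int a=0$.

\begin{theorem}[Miyachi \cite{Mi}]\label{atoms}
Let $\frac n{n+1}<p\le1$. Every $f\in\hpo$ is a sum $\sum\lambda_ia_i$ of multiples of atoms, convergent in $\mathcal D'(\Omega)$, with $\sum|\lambda_i|^p\lesssim\|f\|_{\hpo}^p$. If $f$ has compact support in $\Omega$, the atoms can be taken with supports in one compact subset of $\Omega$.
\end{theorem}

See also \cite[Section 2]{Sh}. To reach our normalization, one cuts the atoms whose balls are too large along a Whitney covering of $\Omega$.

Next we recall some potential theory, for which we refer to \cite{Ba}. Let $\Gamma$ be the fundamental solution, $-\Delta\Gamma=\delta_0$. Let $G(x,y)$ be the Green function of $\Omega$, set equal to zero for $x\notin\Omega$, and let $\omega^y$ be harmonic measure on $\partial\Omega$ with pole $y$. \emph{When $n=2$ we assume throughout that $G$ exists and that $G(x,y)\to0$ as $|x|\to\infty$.} This is true for bounded sets and for simply connected domains, and it is automatic when $n\ge3$. We have the classical identity
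\begin{equation}\label{green}
-\Delta G(\cdot,y)=\delta_y-\omega^y\qquad\text{in }\mathcal D'(\rn).
\end{equation}
For $f\in L^\infty_c(\Omega)$ the function $Gf=\int G(\cdot,y)f(y)\,dy$ is bounded on $\rn$, and by \eqref{green}
\[
-\Delta Gf=\E f:=f-\mu_f,\qquad\text{where}\quad\mu_f=\int f(z)\,\omega^z\,dz .
\]
Since $\mu_f$ lives on $\partial\Omega$, $\E$ is a linear extension operator.

\begin{definition}
We say that $\Omega$ is an $H^p$ regularity domain if
\[
\|\nabla^2Gf\|_{\hpo}\lesssim\|f\|_{\hpo},\qquad f\in L^\infty_c(\Omega).
\]
\end{definition}

Pairing $\E f$ or $\nabla^2Gf$ with a test function amounts to pairing $f$ with a function that is smooth in $\Omega$. Both operators can therefore be applied term by term to the series of Theorem \ref{atoms} when $f\in L_c^\infty(\Omega)$. Hence, for $\frac n{n+1}<p\le1$, they are bounded once they are uniformly bounded on atoms.

Finally we describe the domains used for $p\ge1$. Write $\Sigma=\partial\Omega$, $\Sigma(\xi,r)=\Sigma\cap B(\xi,r)$, and let $\sigma$ be the $(n-1)$-dimensional Hausdorff measure on $\Sigma$.

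\begin{definition}
A bounded domain $\Omega$ is chord-arc if there is $\Lambda>1$ such that, for $\xi\in\Sigma$ and $0<r\le\diam\Omega$:
\begin{itemize}
\item $\Lambda^{-1}r^{n-1}\le\sigma(\Sigma(\xi,r))\le\Lambda r^{n-1}$;
\item $B(\xi,r)$ contains a ball $B(x_{\xi,r},r/\Lambda)\subset\Omega$, and a ball of the same radius disjoint from $\overline\Omega$;
\item any $x,x'\in\Omega$ with $d(x),d(x')\ge r$ and $|x-x'|\le Ar$ are joined by a curve of length at most $C(A)r$ on which $d\ge r/C(A)$.
\end{itemize}
\end{definition}

Bounded Lipschitz domains are chord-arc, and chord-arc domains satisfy \eqref{thick}.

\begin{theorem}[Jerison--Kenig \cite{JK82}, David--Jerison \cite{DJ}, Semmes \cite{Se}]\label{ainfty}
Let $\Omega$ be chord-arc. Then $G(\cdot,y)$ is continuous on $\rn\setminus\{y\}$, and there are $C_0\ge10$, $q>1$ and $\varepsilon_0>0$ such that the following hold whenever $\xi\in\Sigma$, $S=\Sigma(\xi,r)$ and $y\in\Omega\setminus B(\xi,C_0r)$:
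\begin{itemize}
\item[(a)] $\omega^y(S)\approx r^{n-2}G(x_{\xi,r},y)$;
\item[(b)] $\frac1{\omega^y(S)}\int_Sg\,d\omega^y\lesssim\big(\frac1{\sigma(S)}\int_Sg^q\,d\sigma\big)^{1/q}$ for Borel functions $g\ge0$;
\item[(c)] $\sigma(E)/\sigma(S)\lesssim(\omega^y(E)/\omega^y(S))^{\varepsilon_0}$ for Borel sets $E\subset S$.
\end{itemize}
\end{theorem}

Parts (b) and (c) express the $A_\infty$ property of harmonic measure.

\section{Main result}

\begin{definition}
For $y\in\Omega$ let $\theta(y,R)$ be the probability that Brownian motion started at $y$ reaches $\Omega\cap\partial B(y,R)$ before leaving $\Omega$. The decay exponent $\gamma(\Omega)$ is the supremum of all $\gamma\ge0$ for which
\[
\theta(y,R)\lesssim\big(d(y)/R\big)^{\gamma},\qquad y\in\Omega,\ R>0.
\]
If $\Omega$ is chord-arc, $\zeta\in\Sigma$ and $s>0$, we put
\[
\beta(\zeta,s)=\inf_L\frac1{s^n}\int_{\Sigma(\zeta,s)}\dist(z,L)\,d\sigma(z),
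\]
where $L$ runs over all hyperplanes.
\end{definition}

\begin{theorem}\label{main}
Let $\Omega$ be a proper open subset of $\rn$.
\begin{itemize}
\item For $0<p<1$, $\Omega$ is an $H^p$ regularity domain if and only if
\begin{equation}\label{decay}
n\Big(\frac1p-1\Big)<\gamma(\Omega).
\end{equation}
The same condition is necessary and sufficient for the extension operator $\E$ to be bounded from $\hpo$ to $\hprn$.
\item If $\Omega$ is chord-arc, it is an $H^1$ regularity domain if and only if
\begin{equation}\label{carleson}
\int_0^r\int_{\Sigma(\xi,r)}\beta(\zeta,s)\,d\sigma(\zeta)\frac{ds}s\lesssim r^{n-1},\qquad\xi\in\Sigma,\ 0<r\le\diam\Omega.
\end{equation}
\item If $\Omega$ is chord-arc, it is an $H^p$ regularity domain for some $p>1$ if and only if there is $\varepsilon>0$ such that
\begin{equation}\label{power}
\int_{\Sigma(\xi,r)}\beta(\zeta,s)\,d\sigma(\zeta)\lesssim\Big(\frac sr\Big)^{\varepsilon}r^{n-1},\qquad\xi\in\Sigma,\ 0<s\le r\le\diam\Omega.
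\end{equation}
In that case it is a regularity domain for all $p>1$ close enough to $1$.
\end{itemize}
For $p\le1$ the conditions are already necessary for the weaker estimate
\begin{equation}\label{weak}
\|\nabla^2Gf\|_{L^p(\Omega)}\lesssim\|f\|_{\hpo},\qquad f\in L_c^\inf\!\!\phantom{\infty}\hspace{-0.6em}(\Omega).
\end{equation}
\end{theorem}

In \eqref{weak}, as before, $f$ is any bounded function with compact support in $\Omega$.

We always have $\gamma(\Omega)\le1$. Indeed, take a ball $B(z,\rho)\subset\Omega$ touching $\partial\Omega$ at $\xi$, and let $y$ tend to $\xi$ along the radius. Brownian motion from $y$ reaches $B(z,\rho/4)$ before leaving $B(z,\rho)$ with probability comparable to $d(y)/\rho$, so $\theta(y,\rho/2)\gtrsim d(y)/\rho$. Thus there are no regularity domains when $p\le\frac n{n+1}$.

With $\beta^2$ in place of $\beta$, condition \eqref{carleson} is the David--Semmes characterization of uniform rectifiability \cite{DS}, which every chord-arc boundary satisfies. Clearly \eqref{power} implies \eqref{carleson}, and the converse is false. To see this, let
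\[
g(t)=\sum_{k\ge1}k^{-3}2^{-k}\cos(2^kt).
\]
The modulus of continuity of $g'$ is $O((\log\frac1s)^{-2})$. Take a bounded plane domain whose boundary contains the graph of $g$ over $[-10,20]$ and whose normal has this modulus of continuity. Then $\beta(\zeta,s)\lesssim(\log\frac1s)^{-2}$ for small $s$, and \eqref{carleson} holds. On the other hand, testing against $\cos(2^kt)$ gives
\[
\int_0^{2\pi}|g(t+h)+g(t-h)-2g(t)|\,dt\gtrsim k^{-3}2^{-k},\qquad2^{-k}\le h\le2^{1-k}.
\]
Second differences annihilate affine functions, so averaging in $h$ yields $\int_\Sigma\beta(\zeta,C2^{-k})\,d\sigma\gtrsim k^{-3}$, and \eqref{power} fails.

The next two propositions put the conditions of the theorem in the form in which we use them. The first says that a gain within a bounded number of scales improves the exponent.

\begin{proposition}\label{iterate}
Let $a\ge0$, $0<c<1$ and $J\in\mathbb N$. Suppose that for every $y\in\Omega$ there is $j\in\{1,\dots,J\}$ with $\theta(y,2^jd(y))\le c\,2^{-(j+2)a}$. Then $\gamma(\Omega)>a$. In particular, \eqref{thick} implies $\gamma(\Omega)>0$.
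\end{proposition}

\begin{proof}
The function $\Theta(t)=\sup_y\theta(y,td(y))$ is nonincreasing and at most $1$. Let $t\ge2^{J+1}$. If $|z-y|=2^jd(y)$, then $d(z)\le2^{j+1}d(y)$, and to go from $z$ to $\partial B(y,td(y))$ one must travel a distance at least $td(y)/2\ge2^{-j-2}t\,d(z)$. By the strong Markov property,
\[
\Theta(t)\le\max_{1\le j\le J}c\,2^{-(j+2)a}\,\Theta(2^{-j-2}t).
\]
Choose $\gamma>a$ with $c\,2^{(J+2)(\gamma-a)}\le1$. By induction, $t^\gamma\Theta(t)\le2^{(J+1)\gamma}$ for all $t>0$.

If \eqref{thick} holds, Brownian motion from $y$ lies in $\Omega^c$ at time $d(y)^2$ with probability at least some $c_1>0$. For large $J$ it has left $B(y,2^Jd(y))$ by that time with probability less than $c_1/2$. So the hypothesis holds with $a=0$ and $c=1-c_1/2$.
\end{proof}

Now let $\Omega$ be chord-arc. We will often use that $\beta\lesssim1$ and that
\begin{equation}\label{mono}
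\beta(\zeta,s)\le(s'/s)^n\beta(\zeta',s')\qquad\text{if }B(\zeta,s)\subset B(\zeta',s').
\end{equation}
For $\kappa\ge0$ put
\[
J_r^\kappa(\zeta)=\int_0^r\beta(\zeta,s)\Big(\frac rs\Big)^\kappa\frac{ds}s,
\]
and consider the inequality
\begin{equation}\label{omegac}
\int_{\Sigma(\xi,r)}J_r^\kappa\,d\omega^y\lesssim\omega^y(\Sigma(\xi,r)),\qquad y\in\Omega\setminus B(\xi,C_0r).
\end{equation}

\begin{proposition}\label{transfer}
Let $\Omega$ be chord-arc. Condition \eqref{carleson} implies \eqref{omegac} for $\kappa=0$, and \eqref{power} implies \eqref{omegac} for all small $\kappa>0$. Conversely, suppose that for each $\xi\in\Sigma$ and each small $r$, \eqref{omegac} holds for at least one $y\in\Omega\setminus B(\xi,C_0r)$, with a uniform constant. Then \eqref{carleson} holds if $\kappa=0$, and \eqref{power} holds if $\kappa>0$.
\end{proposition}

\begin{proof}
Write $S=\Sigma(\xi,r)$. Since $\beta$ is bounded, estimates for small $r$ extend to all $r\le\diam\Omega$ by covering.

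Let $\kappa=0$. By Chebyshev's inequality, together with Theorem \ref{ainfty}(c) in the converse direction, either hypothesis gives
\begin{equation}\label{small}
\sigma(\{\zeta\in S:J^0_r(\zeta)>\lambda\})/\sigma(S)\to0\quad\text{as }\lambda\to\infty,
\end{equation}
uniformly in $\xi$ and small $r$. We apply the John--Nirenberg argument, using dyadic cubes on $\Sigma$ \cite{DS}. For a cube $Q$ of generation $k$ let $\beta_Q=\sup_{\zeta\in Q}\beta(\zeta,2^{-k})$ and $\Phi_Q=\sum_{Q'\subset Q}\beta_{Q'}\chi_{Q'}$. By \eqref{mono}, $1+\Phi_Q\approx1+J^0_{2^{-k}}$ on $Q$. So by \eqref{small} there is $\lambda$ with $\sigma(\{\Phi_Q>\lambda\})\le\sigma(Q)/2$ for all small $Q$. Consider the maximal cubes $Q'\subset Q$ for which $\sum_{Q'\subset Q''\subset Q}\beta_{Q''}>\lambda$. They cover $\{\Phi_Q>\lambda\}$, their total measure is at most $\sigma(Q)/2$, and $\Phi_Q\le\lambda+\Phi_{Q'}$ on each of them. Iterating, we get $\sigma(\{\Phi_Q>j\lambda\})\le2^{-j}\sigma(Q)$. Hence $\int_S(J_r^0)^q\,d\sigma\lesssim\sigma(S)$. This gives \eqref{carleson}, and by Theorem \ref{ainfty}(b) it also gives \eqref{omegac}.

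If \eqref{power} holds, then Theorem \ref{ainfty}(b) and $\beta^q\lesssim\beta$ give $\int_S\beta(\cdot,s)\,d\omega^y\lesssim(s/r)^{\varepsilon/q}\omega^y(S)$, and \eqref{omegac} follows for $\kappa<\varepsilon/q$. Conversely, \eqref{omegac} and \eqref{mono} give $\int_S\beta(\cdot,s)\,d\omega^y\lesssim(s/r)^\kappa\omega^y(S)$ for $s\le r/2$. By Chebyshev's inequality and Theorem \ref{ainfty}(c), the part of $S$ where $\beta(\cdot,s)>(s/r)^{\kappa/2}$ has $\sigma$-measure $\lesssim(s/r)^{\varepsilon_0\kappa/2}\sigma(S)$. For $\kappa>0$ this proves \eqref{power}.
\end{proof}

\section{Proof of sufficiency}

For $p<1$ we need only one lemma.

\begin{lemma}\label{measure}
Let $0<\alpha<\gamma$ and $\alpha<1$. Let $\nu$ be a signed measure with $\nu(\rn)=0$, $|\nu|(\rn)\le m$ and $|\nu|(\rn\setminus B(y,R))\le m(\rho/R)^\gamma$ for $R\ge\rho$. Then $\|\nu\|_{\hprn}\lesssim m\rho^\alpha$.
\end{lemma}

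\begin{proof}
First suppose that $\nu$ is carried by $B(y,\rho)$. The weak type $(1,1)$ inequality and $p<1$ give $\int_{B(y,2\rho)}(M\nu)^p\lesssim m^p\rho^{n(1-p)}$. Outside $B(y,2\rho)$ the cancellation gives $M\nu(x)\lesssim m\rho|x-y|^{-n-1}$. Since $(n+1)p>n$ and $n(1-p)=\alpha p$, the estimate follows.

In general let $A_0=B(y,\rho)$ and $A_j=B(y,2^j\rho)\setminus B(y,2^{j-1}\rho)$ for $j\ge1$. Then $\nu=\sum_j\nu_j$ with $\nu_j=\nu|_{A_j}-\nu(A_j)\delta_y$, and the first case gives $\|\nu_j\|_{\hprn}\lesssim m2^{-j\gamma}(2^j\rho)^\alpha$. The $p$-th powers of these numbers are summable.
\end{proof}

In the remaining lemmas of this section $\Omega$ is chord-arc, and we write $u=G(\cdot,y)$ and $\omega=\omega^y$. Thus $u\ge0$, $u=0$ outside $\Omega$, and $\Delta u=\omega$ away from $y$. For each $\xi\in\Sigma$ and $r$ choose a hyperplane which attains the infimum defining $\beta(\xi,r)$ and meets $\overline B(\xi,r)$, and let $\ell_{\xi,r}$ be a signed distance to it. Also put
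\[
\tilde\beta(\zeta,r)=\sum_{j\ge0}2^{-j}\beta(\zeta,2^{3-j}r).
\]
The first part of the next lemma is a standard fact about Ahlfors regular sets (compare \cite{DS}).

\begin{lemma}\label{planes}
Let $\ell,\ell'$ be affine functions with unit gradients such that $\int_{\Sigma(\xi,r)}(|\ell|+|\ell'|)\,d\sigma\le\varepsilon r^n$. Then, for one choice of sign, $|\ell\mp\ell'|\lesssim\varepsilon r$ on $B(\xi,4r)$. Consequently,
\begin{equation}\label{telescope}
r^{-1}|\ell_{\xi,r}(\zeta)|+\beta(\xi,r)\lesssim\tilde\beta(\zeta,r),\qquad\zeta\in\Sigma(\xi,4r).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\varepsilon>0$ and $\nabla\ell\cdot\nabla\ell'\ge0$. On a set $E\subset\Sigma(\xi,r)$ with $\sigma(E)\gtrsim r^{n-1}$ we have $|\ell|+|\ell'|\lesssim\varepsilon r$. So it suffices to show that $b=|\nabla(\ell-\ell')|\lesssim\varepsilon$. Suppose $b>0$. The gradients of $\ell+\ell'$ and $\ell-\ell'$ are orthogonal, and the first has length at least $\sqrt2$. Hence $E$ lies within distance $\tau r$ of the $(n-2)$-plane $\{\ell=\ell'=0\}$, where $\tau=C\varepsilon/b$. If $\tau<1$, then $E$ is covered by $O(\tau^{2-n})$ balls of radius $\tau r$, so $\sigma(E)\lesssim\tau r^{n-1}$. Therefore $\tau\gtrsim1$, as required.

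For \eqref{telescope}, note that $B(\xi,r)\subset B(\zeta,8r)$. Compare $\ell_{\xi,r}$ with $\ell_{\zeta,8r}$, and then $\ell_{\zeta,t}$ with $\ell_{\zeta,t/2}$ for $t=2^{3-j}r$. By the first part and \eqref{mono}, the successive changes in $|\ell(\zeta)|$ are $\lesssim t\beta(\zeta,t)$. Since $|\ell_{\zeta,t}(\zeta)|\le t\to0$, the estimate follows.
\end{proof}

We now show that if $\omega$ is concentrated near a hyperplane, then $u$ is small on one side of it.

\begin{lemma}\label{barrier}
Let $\xi\in\Sigma$, $r\le\diam\Omega$ and $y\notin B(\xi,5r)$. Then
\begin{equation}\label{mass}
\int_{B(\xi,r)}u\lesssim r^2\,\omega(\Sigma(\xi,4r)).
\end{equation}
If $\ell$ is affine with unit gradient, then, after replacing $\ell$ by $-\ell$ if necessary,
\begin{equation}\label{side}
\int_{B(\xi,r)\cap\{\ell<0\}}u\lesssim r\int_{\Sigma(\xi,4r)}|\ell|\,d\omega .
\end{equation}
\end{lemma}

\begin{proof}
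Inside the exterior ball we can find a ball $B_0=B(z_0,\frac r{2\Lambda})$ with $|\ell(z_0)|\ge\frac r{2\Lambda}$. Choose the sign so that $t=-\ell$ is positive at $z_0$. Put $s=|z-z_0|^2/(9r^2)$ and $\psi=(1-s)_+^N$. For $s<1$,
\begin{align*}
\Delta\psi&=\frac{N(1-s)^{N-2}}{9r^2}\big[4(N-1)s-2n(1-s)\big],\\
\Delta(t\psi)&=\frac{N(1-s)^{N-2}}{9r^2}\Big[t\big(4(N-1)s-(2n+4)(1-s)\big)+4t(z_0)(1-s)\Big].
\end{align*}
Outside $B_0$ we have $s\ge(6\Lambda)^{-2}$, and we fix $N\ge3$ so large that $4(N-1)s\ge2n+5$ there. On $B(\xi,r)$ we have $s\le4/9$. Hence, outside $B_0$, $\Delta\psi$ is nonnegative and is $\gtrsim r^{-2}$ on $B(\xi,r)$. Since $u=0$ on $B_0$ and $\psi$ is supported in $B(\xi,4r)$, the identity $\int u\Delta\psi=\int\psi\,d\omega$ gives \eqref{mass}.

Similarly, the distribution $\Delta(t_+\psi)$ is the sum of $\chi_{\{t>0\}}\Delta(t\psi)$ and a nonnegative measure on $\{t=0\}$. Outside $B_0$ the first term is nonnegative and is $\gtrsim r^{-1}$ on $B(\xi,r)\cap\{t>0\}$. Pairing with the continuous function $u$ gives \eqref{side}.
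\end{proof}

To measure how far $u$ is from being linear on each side of the best plane, set
\[
e(\xi,r)=\inf_{\lambda_1,\lambda_2\in\mathbb R}\frac1{r^{n+1}}\int_{B(\xi,r)}\big|u-\lambda_1\ell_{\xi,r}-\lambda_2|\ell_{\xi,r}|\big| .
\]

\begin{lemma}\label{excess}
There is $\eta\in(0,\frac18)$ such that, for $\xi\in\Sigma$ and $y\notin B(\xi,5r)$,
\[
e(\xi,\eta r)\le\tfrac12\,e(\xi,r)+C\,T(\xi,r),\qquad T(\xi,r):=r^{1-n}\int_{\Sigma(\xi,4r)}\tilde\beta(\zeta,r)\,d\omega(\zeta).
\]
\end{lemma}

\begin{proof}
Write $e$, $T$, $\beta$, $\ell$ for the objects associated with $(\xi,r)$, and let $W=r^{1-n}\omega(\Sigma(\xi,4r))$. In this proof, dependence on $\eta$ is shown explicitly. By \eqref{telescope} and \eqref{mass},
\begin{equation}\label{TW}
r^{-n}\int_{\Sigma(\xi,4r)}|\ell|\,d\omega+\beta W\lesssim T\lesssim W,\qquad r^{-n-1}\int_{B(\xi,r)}u\lesssim W.
\end{equation}
If $|\ell(\xi)|>\eta r$, then $|\ell|>\eta r/2$ on $\Sigma(\xi,\eta r/2)$, so $\beta\gtrsim\eta^n$. In this case $e(\xi,\eta r)\le C_\eta W\le C_\eta T$ and we are done.

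Suppose $|\ell(\xi)|\le\eta r$, and orient $\ell$ as in \eqref{side}. Let $\xi_1$ be the projection of $\xi$ to $\{\ell=0\}$, let $B_1=B(\xi_1,r/2)\subset B(\xi,r)$, and let $z^*$ be the reflection of $z$ in $\{\ell=0\}$. Define
\[
w(z)=\int_{B_1}\big(\Gamma(z-\zeta^*)-\Gamma(z-\zeta)\big)\,d\omega(\zeta),\qquad h(z)=u(z)-u(z^*)-w(z).
\]
Then $h$ is harmonic in $B_1$ and odd under the reflection. Since $|\zeta-\zeta^*|=2|\ell(\zeta)|$ and $\int_{B(0,r)}|\nabla\Gamma|\lesssim r$, we have $\int_{B_1}|w|\lesssim r^{n+1}T$. Together with \eqref{side} this gives
\begin{equation}\label{approx}
\int_{B_1}|u-h\chi_{\{\ell>0\}}|\lesssim r^{n+1}T.
\end{equation}
On $\{\ell>0\}$ the competitors in the definition of $e$ are multiples of $\ell$. So by \eqref{approx} and oddness,
\[
\inf_\lambda\int_{B_1}|h-\lambda\ell|\lesssim r^{n+1}(e+T),\qquad\int_{B_1}|h|\lesssim r^{n+1}W.
\]
The first order Taylor polynomial of $h$ at $\xi_1$ has the form $\lambda\ell$. By interior estimates, $|\lambda|\lesssim W$ and $|\nabla^2h|\lesssim(e+T)/r$ on $B(\xi_1,r/4)$. Hence $|h-\lambda\ell|\lesssim\eta^2r(e+T)$ on $B(\xi,\eta r)\subset B(\xi_1,2\eta r)$, and by \eqref{approx}
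\[
(\eta r)^{-n-1}\int_{B(\xi,\eta r)}|u-\lambda\ell_+|\le C\eta\,e+C_\eta T.
\]
By Lemma \ref{planes} and \eqref{mono}, one of the functions $\ell'=\pm\ell_{\xi,\eta r}$ satisfies $|\ell-\ell'|\le C_\eta r\beta$ on $B(\xi,\eta r)$. Replacing $\ell_+$ by $\ell'_+$ therefore costs at most $C_\eta\beta W\le C_\eta T$. It remains to fix $\eta$ with $C\eta\le\frac12$.
\end{proof}

Fix $\kappa_0\in(0,1)$ with $\eta^{-\kappa_0}\le\frac32$.

\begin{lemma}\label{local}
If $0\le\kappa\le\kappa_0$, $\xi_0\in\Sigma$ and $y\notin B(\xi_0,100r)$, then
\[
\int_{\Omega\cap B(\xi_0,r)}|\nabla^2u|\Big(\frac rd\Big)^\kappa dx\lesssim\int_{\Sigma(\xi_0,15r)}\big(1+J^\kappa_{15r}\big)\,d\omega .
\]
\end{lemma}

\begin{proof}
We first observe that if $v$ is harmonic in $B(x,\rho)$, $\ell$ is affine with unit gradient, and $g=\lambda_1\ell+\lambda_2|\ell|$, then
\begin{equation}\label{interior}
|\nabla^2v(x)|\lesssim\rho^{-n-2}\int_{B(x,\rho)}|v-g|.
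\end{equation}
This is the usual interior estimate if $g$ is affine on $B(x,\rho/2)$. Otherwise $\{\ell=0\}$ meets that ball. Take a nonnegative cutoff $\phi\in C_0^\infty(B(x,\rho))$ equal to $1$ on $B(x,3\rho/4)$. Then $|\lambda_2|\rho^{n-1}\lesssim|\int(g-v)\Delta\phi|\lesssim\rho^{-2}\int|v-g|$, so $g$ may be replaced by the affine function $\lambda_1\ell$.

Let $r_k=3\eta^kr$. For $\xi\in\Sigma(\xi_0,3r)$ define
\[
e_0(\xi)=Cr^{1-n}\omega(\Sigma(\xi_0,15r)),\qquad e_{k+1}(\xi)=\tfrac12e_k(\xi)+C\,T(\xi,r_k).
\]
For large $C$ we have $e(\xi,r_k)\le e_k(\xi)$, by \eqref{mass} and Lemma \ref{excess}. Suppose $x\in\Omega\cap B(\xi_0,r)$ and $r_{k+1}<3d(x)\le r_k$. Every $\xi\in\Sigma\cap B(x,2d(x))$ lies in $\Sigma(\xi_0,3r)$ and satisfies $B(x,d(x)/2)\subset B(\xi,r_k)$. So \eqref{interior} gives $|\nabla^2u(x)|\lesssim e_k(\xi)/r_k$. These points $\xi$ form a set of measure $\approx r_k^{n-1}$. Averaging over them and integrating in $x$, we find that the left side of the lemma is at most a constant times
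\[
\int_{\Sigma(\xi_0,3r)}\sum_k\eta^{-k\kappa}e_k\,d\sigma\lesssim\omega(\Sigma(\xi_0,15r))+\int_{\Sigma(\xi_0,3r)}\sum_k\eta^{-k\kappa}T(\xi,r_k)\,d\sigma(\xi),
\]
where we used $\frac12\eta^{-\kappa}\le\frac34$. By Fubini's theorem the last term is
\[
\lesssim\int_{\Sigma(\xi_0,15r)}\sum_k\eta^{-k\kappa}\tilde\beta(\zeta,r_k)\,d\omega(\zeta).
\]
Finally, \eqref{mono} shows that $\sum_k\eta^{-k\kappa}\beta(\zeta,2^{3-j}r_k)\lesssim1+J^\kappa_{15r}(\zeta)$ uniformly in $j\ge0$. Multiplying by $2^{-j}$ and summing completes the proof.
\end{proof}

For $x,y\in\Omega$ let $K(x,y)=|\nabla_x^2G(x,y)|$ if $|x-y|\ge d(y)/20$, and $K(x,y)=0$ otherwise. By Proposition \ref{iterate} we may fix $\delta$ with $0<\delta<\gamma(\Omega)$.

\begin{lemma}\label{kernel}
If \eqref{omegac} holds for some $\kappa\in[0,\kappa_0]$, then
\begin{equation}\label{k1}
\int_\Omega K(x,y)\,d(x)^{-\kappa}\,dx\lesssim d(y)^{-\kappa}.
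\end{equation}
Moreover, on any chord-arc domain,
\begin{equation}\label{k2}
\int_\Omega K(x,y)\,d(y)^{\frac\delta2-2}\,dy\lesssim d(x)^{\frac\delta2-2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $y$. For all $s>0$ we have $1-\omega(\overline B(y,s))\le\theta(y,s)\lesssim(d(y)/s)^\delta$. By \eqref{green}, the mean of $u$ over $\partial B(y,t)$ is a constant multiple of $\int_t^\infty s^{1-n}(1-\omega(\overline B(y,s)))\,ds$. Let
\[
A_R=\{x\in\Omega:R\le|x-y|<2R\},\qquad R=2^jd(y)/21,\quad j\ge0 .
\]
It follows that
\begin{equation}\label{annulus}
R^{-2}\int_{A_R}u+\omega\big(\rn\setminus B(y,R/4)\big)\lesssim\big(d(y)/R\big)^\delta .
\end{equation}
Put $\rho=R/(30C_0)$. At the points of $A_R$ with $d(x)\ge\rho/2$ we have $d(x)\approx R$ and, since $u$ is nonnegative and harmonic nearby, $|\nabla^2u|\lesssim R^{-2}u$. The rest of $A_R$ is covered by boundedly many balls $B(\xi,\rho)$ with $\xi\in\Sigma$ and $|\xi-y|\ge R/2=15C_0\rho$. On these balls we use Lemma \ref{local} and \eqref{omegac}. By \eqref{annulus} the result is
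\[
\int_{A_R}|\nabla^2u|\,d^{-\kappa}\,dx\lesssim R^{-\kappa}\big(d(y)/R\big)^\delta,
\]
and summing over $R$ gives \eqref{k1}.

Next let $s=2^{-i}\rho/2$ with $i\ge0$. The set $\{x\in A_R:s/2\le d(x)<s\}$ is covered by balls $B(\xi,2s)$ with $s$-separated centers $\xi\in\Sigma$. By \eqref{mass} and \eqref{annulus}, the integral of $u$ over this set is $\lesssim s^2(d(y)/R)^\delta$. Summing over $s$, and adding the part where $d\approx R$, we get $\int_{A_R}u\,d^{\delta/2-2}\,dx\lesssim R^{\delta/2}(d(y)/R)^\delta$. Hence
\begin{equation}\label{k3}
\int_{\Omega\setminus B(y,d(y)/21)}G(x,y)\,d(x)^{\frac\delta2-2}\,dx\lesssim d(y)^{\frac\delta2}.
\end{equation}
If $K(x,y)\ne0$, then $d(x)\le21|x-y|$, so $G(\cdot,y)$ is harmonic in $B(x,d(x)/21)$ and $K(x,y)\lesssim d(x)^{-2}G(x,y)$. Now \eqref{k2} follows from \eqref{k3} and the symmetry of $G$.
\end{proof}

\begin{proof}[Proof of sufficiency]
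\emph{Case $p<1$.} Choose $\gamma$ with $\alpha<\gamma<\gamma(\Omega)\le1$. Each $\omega^z$ is then a probability measure, and $\omega^y(\rn\setminus B(y,R))\lesssim(d(y)/R)^\gamma$. Let $a$ be an atom with ball $B(y,r)$, and write $d=d(y)$. For a Borel set $E$, the function $z\mapsto\omega^z(E)$ is nonnegative and harmonic in $B(y,d)$. So for $|z-y|\le r$,
\[
|\omega^z(E)-\omega^y(E)|\lesssim\frac rd\,\omega^y(E).
\]
Since $\|a\|_1\lesssim r^{-\alpha}$, for both kinds of atoms we obtain the inequality of measures
\[
|\mu_a|\lesssim r^{-\alpha}\,\frac rd\,\omega^y\le d^{-\alpha}\omega^y .
\]
Also $\mu_a(\rn)=\int a$. If $r=d/8$, we apply Lemma \ref{measure} to $a-\mu_a$ with $m\approx d^{-\alpha}$ and $\rho=d$. If $\int a=0$, then $a$ is a bounded multiple of an ordinary atom of $\hprn$, and we apply the lemma to $\mu_a$. In both cases $\|\E a\|_{\hprn}\lesssim1$, so $\E$ is bounded.

It remains to see that boundedness of $\E$, for any $p<1$, implies regularity. The Riesz transforms $R_i$ are bounded on $\hprn$ \cite{St}. Since $-\Delta Gf=\E f$, taking Fourier transforms shows that $\partial_i\partial_jGf-R_iR_j\E f$ is a polynomial. Its convolution with $\varphi_t$ tends to zero uniformly as $t\to\infty$, because $Gf$ is bounded and $R_iR_j\E f\in\hprn$. So the polynomial is zero. Thus $\|\nabla^2Gf\|_{\hprn}\lesssim\|f\|_{\hpo}$, and we restrict to $\Omega$.

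\medskip
\emph{Case $p=1$.} Since $\Omega$ is bounded, $Gf=\Gamma*\E f$. If $f$ is supported in $\overline B(y,d/8)$, where $d=d(y)$, then
\begin{align}
\nabla^2Gf(x)&=\nabla^2(\Gamma*f)(x)+O\big(d^{-n}\|f\|_1\big),&&x\in B(y,d/2),\label{near}\\
|\nabla^2Gf(x)|&\le\int K(x,z)|f(z)|\,dz,&&x\in\Omega\setminus B(y,d/4).\label{far}
\end{align}
Let $f=a$ be an atom. For $x\in\Omega\setminus B(y,d/4)$, the function $Ga$ is harmonic in $B(x,d(x)/10)$, so $M_\Omega(\nabla^2Ga)(x)=|\nabla^2Ga(x)|$ by the mean value property. By Proposition \ref{transfer}, \eqref{k1} holds with $\kappa=0$. So by \eqref{far} these points contribute $O(1)$ to $\|\nabla^2Ga\|_{H^1(\Omega)}$. For $x\in B(y,d/4)$ we have $B(x,d(x)/10)\subset B(y,d/2)$, so by \eqref{near} their contribution is
\[
\lesssim1+\int_{B(y,d/4)}M\big(\nabla^2(\Gamma*a)\big)\lesssim1.
\]
In the last step we used the boundedness of the Riesz transforms on $H^1(\rn)$ if $\int a=0$, and $L^2$ estimates if $r=d/8$.

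\medskip
\emph{Case $p>1$.} By Proposition \ref{transfer}, \eqref{k1} holds for all small $\kappa>0$. Let $b=2-\delta/2$, let $p'$ be the conjugate exponent, and put $v=d^{-b/p'}$. If $p$ is close enough to $1$, then \eqref{k1} with $\kappa=b(p-1)$ and \eqref{k2} say that
\[
\int_\Omega K(x,y)v(x)^p\,dx\lesssim v(y)^p,\qquad\int_\Omega K(x,y)v(y)^{p'}\,dy\lesssim v(x)^{p'}.
\]
By Schur's test, the integral operator with kernel $K$ is bounded on $L^p(\Omega)$. Write $f=\sum f_i$, where the $f_i$ vanish outside disjoint subsets of balls $B(y_i,d(y_i)/8)$, and the balls $B_i=B(y_i,d(y_i)/4)$ have bounded overlap. By \eqref{far},
\[
|\nabla^2Gf|\le\sum_i\chi_{B_i}|\nabla^2Gf_i|+\int K(\cdot,z)|f(z)|\,dz .
\]
By \eqref{near} and the Calder\'on--Zygmund inequality, $\|\nabla^2Gf_i\|_{L^p(B_i)}\lesssim\|f_i\|_p$. This completes the proof.
\end{proof}

\section{Proof of necessity}

We start with $p<1$, where $\Omega$ is arbitrary. Fix $y\in\Omega$, write $u=G(\cdot,y)$, and let
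\[
m(r)=\sup\{u(x):|x-y|\ge r\}.
\]
This function is finite and nonincreasing, and it tends to $0$ at infinity. The next lemma says that each drop of $m$ forces $\nabla^2u$ to be large on a fixed proportion of an annulus.

\begin{lemma}\label{contact}
For every $A\ge1$ there is $c=c(n,A)>0$ with the following property. If $b=m(r)-m(2r)>0$ and $m(r/2)-m(r)\le Ab$, then
\[
\big|\{x\in\Omega:r/2<|x-y|<4r,\ |\nabla^2u(x)|\ge cb/r^2\}\big|\ge cr^n.
\]
\end{lemma}

\begin{proof}
By translation and scaling, take $y=0$ and $r=1$. Let $D=\{\frac34\le|x|\le3\}$ and $h(x)=\frac12(|x|^{-N}-1)$, with $N$ so large that $h\ge A+1$ on $\{|x|=\frac34\}$. Note that $h\ge-\frac12$, and that $h\le0$ for $|x|\ge1$. At every point of $D$, the tangential eigenvalues of $\nabla^2h$ are at most $-c_1<0$.

Since $m(1)>m(2)$, there is $x_0\in\Omega$ with $1\le|x_0|<2$ and $u(x_0)>m(1)-b/20$. Let $u_\varepsilon=u*\varphi_\varepsilon$ with $\varepsilon$ small. By \eqref{green}, $u_\varepsilon$ is smooth and subharmonic near $D$. Also $u_\varepsilon(x_0)=u(x_0)$, $u_\varepsilon\le m(1/2)$ on the inner sphere of $D$, and $u_\varepsilon\le m(2)$ on the outer sphere. For $v\in\rn$ with $|v|\le b/20$ consider
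\[
F_v(x)=u_\varepsilon(x)-m(1)-bh(x)-v\cdot x .
\]
Then $F_v(x_0)\ge-3b/20$, whereas $F_v\le-7b/20$ on $\partial D$. So $F_v$ attains its maximum over $D$ at an interior point. At that point $\nabla u_\varepsilon-b\nabla h=v$ and $\nabla^2u_\varepsilon\le b\nabla^2h$. Since $m(1)\ge b$, we also have there
\[
u_\varepsilon\ge m(1)-\frac b2-\frac{3b}{20}-\frac{3b}{20}\ge\frac b5 .
\]
Hence the image of the compact set
\[
S_\varepsilon=\{x\in D:u_\varepsilon(x)\ge b/5,\ \nabla^2u_\varepsilon(x)\le b\nabla^2h(x)\}
\]
under $\nabla u_\varepsilon-b\nabla h$ contains $B(0,b/20)$. On $S_\varepsilon$ the matrix $\nabla^2u_\varepsilon$ is bounded above by $Cb$ times the identity and has nonnegative trace, so $|\nabla^2u_\varepsilon|\lesssim b$. The area formula now gives $|S_\varepsilon|\ge c$.

The set $S$ of points which lie in infinitely many $S_{1/k}$ has measure at least $c$. For almost every $x\in S$ we have $u(x)=\lim u_{1/k}(x)\ge b/5$, and therefore $x\in\Omega$. Near such a point $u_\varepsilon=u$ for small $\varepsilon$. Thus $\nabla^2u(x)\le b\nabla^2h(x)$, and $\nabla^2u(x)$ has an eigenvalue at most $-c_1b$.
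\end{proof}

\begin{lemma}\label{sum}
Let $0<p<1$ and $r_j=2^jd(y)$. Then
\[
\sum_{j\in\mathbb Z}\big(r_j^\alpha\,\theta(y,2r_j)\big)^p\lesssim\int_\Omega|\nabla^2u|^p\,dx .
\]
\end{lemma}

\begin{proof}
Put $b_j=m(r_j)-m(r_{j+1})$ and $c_j=r_j^{n-2p}b_j^p$, and fix $A$ with $A^p=2^{n-2p+1}$. If $b_{j-1}\le Ab_j$, Lemma \ref{contact} bounds $c_j$ by a constant times the integral of $|\nabla^2u|^p$ over $\Omega\cap\{r_j/2<|x-y|<4r_j\}$. Otherwise $c_j\le c_{j-1}/2$. Hence for every $k$,
\[
\sum_{j\le k}c_j\le C\int_\Omega|\nabla^2u|^p+\frac12\sum_{j\le k}c_j .
\]
The sum is finite, because $m(r)=O(r^{2-n}\log\frac1r)$ as $r\to0$ and $p<1$. So the last term can be absorbed, and we let $k\to\infty$. Since $m(r_j)^p\le\sum_{i\ge j}b_i^p$ and $n-2p>0$, we obtain
\[
\sum_j\big(r_j^{\alpha}\,r_j^{n-2}m(r_j)\big)^p=\sum_jr_j^{n-2p}m(r_j)^p\lesssim\sum_jc_j\lesssim\int_\Omega|\nabla^2u|^p .
\]

It remains to show that $\theta(y,2r)\lesssim r^{n-2}m(r)$. Let $G'$ and $\omega'$ be the Green function and harmonic measure of $\Omega\cap B(y,2r)$ with pole $y$. Take a nonnegative $\phi\in C_0^\infty(\rn)$ which vanishes on $B(y,r)$, equals $1$ on $\partial B(y,2r)$, and satisfies $|\Delta\phi|\lesssim r^{-2}$. Since $G'\le u$, \eqref{green} gives
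\[
\theta(y,2r)\le\int\phi\,d\omega'=\int G'\Delta\phi\lesssim r^{n-2}m(r).\qedhere
\]
\end{proof}

For $p\ge1$ we need a converse to Lemma \ref{local}. The idea is that the zero set of a first order Taylor polynomial of $u$ is a good approximating plane for $\Sigma$.

\begin{lemma}\label{lower}
Let $\Omega$ be chord-arc and $\kappa\ge0$. There is $C_1\ge2C_0$ such that, for $\xi_0\in\Sigma$ and $y\in\Omega\setminus B(\xi_0,2C_1r)$,
\[
\int_{\Sigma(\xi_0,r)}J_r^\kappa\,d\omega^y\lesssim\int_{\Omega\cap B(\xi_0,C_1r)}|\nabla^2u|\Big(\frac rd\Big)^\kappa dx .
\]
\end{lemma}

\begin{proof}
Let $\zeta\in\Sigma(\xi_0,2r)$, $s\le2r$ and $z\in\Sigma(\zeta,s)$. Let $P_{\zeta,s}$ be the first order Taylor polynomial of $u$ at $x_{\zeta,s}$. With a large constant $C$, put
\[
U(z,s)=\{x\in\Omega\cap B(z,Cs):d(x)\ge s/C\},\qquad H(z,s)=s^{1-n}\int_{U(z,s)}|\nabla^2u| .
\]
We take $C_1$ so large that all these sets lie in $B(\xi_0,C_1r)$. The points $x_{\zeta,s}$ and $x_{z,s/2}$ are joined by a curve of length $\lesssim s$ whose $cs$-neighborhood lies in $U(z,s)$. By the mean value property, $|\nabla^2u|\lesssim H(z,s)/s$ along this curve, and so
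\[
|P_{\zeta,s}(z)-P_{z,s/2}(z)|\lesssim sH(z,s).
\]
The same argument applies to $P_{z,t}$ and $P_{z,t/2}$. Moreover $|P_{z,t}(z)|\lesssim u(x_{z,t})\to0$ as $t\to0$. Therefore
\begin{equation}\label{taylor}
|P_{\zeta,s}(z)|\lesssim s\sum_{j\ge0}2^{-j}H(z,2^{-j}s).
\end{equation}

Write $P=P_{\zeta,s}$ and $I=s^{1-n}\int_{\Sigma(\zeta,s)}|P|\,d\sigma$. Using the plane $\{P=0\}$ when $\nabla P\ne0$, we see that $s|\nabla P|\beta(\zeta,s)\le I$. Also $u(x_{\zeta,s})=P(x_{\zeta,s})\lesssim I+s|\nabla P|$. Since $\beta\lesssim1$, these two inequalities give $\beta(\zeta,s)u(x_{\zeta,s})\lesssim I$. By Theorem \ref{ainfty}(a) and \eqref{taylor},
\[
\beta(\zeta,s)\,\omega^y(\Sigma(\zeta,s))\lesssim\sum_{j\ge0}2^{-j}\int_{\Sigma(\zeta,s)}H(z,2^{-j}s)\,d\sigma(z).
\]
By \eqref{mono}, $\beta(\zeta',s/2)\lesssim\beta(\zeta,s)$ for $\zeta\in\Sigma(\zeta',s/2)$. Averaging over such $\zeta$ and using Fubini's theorem twice, we get
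\begin{align*}
\int_{\Sigma(\xi_0,r)}\beta(\zeta',s/2)\,d\omega^y(\zeta')&\lesssim s^{1-n}\int_{\Sigma(\xi_0,2r)}\beta(\zeta,s)\,\omega^y(\Sigma(\zeta,s))\,d\sigma(\zeta)\\
&\lesssim\sum_{j\ge0}2^{-j}\int_{\Sigma(\xi_0,4r)}H(z,2^{-j}s)\,d\sigma(z).
\end{align*}
Integrate this against $(r/s)^\kappa\,ds/s$ over $(0,2r)$ and substitute $t=2^{-j}s$. This gives
\[
\int_{\Sigma(\xi_0,r)}J_r^\kappa\,d\omega^y\lesssim\int_0^{2r}\int_{\Sigma(\xi_0,4r)}\Big(\frac rt\Big)^\kappa H(z,t)\,d\sigma(z)\frac{dt}t .
\]
Since $x\in U(z,t)$ forces $t\approx d(x)$ and $|z-x|\lesssim d(x)$, one more application of Fubini's theorem proves the lemma.
\end{proof}

\begin{proof}[Proof of necessity]
Regularity implies \eqref{weak}, and we saw in Section 4 that boundedness of $\E$ implies regularity. So we assume only \eqref{weak}. We test it with $f=\varphi_t(\cdot-y)$, where $t\le d(y)$. By the mean value property, $Gf=G(\cdot,y)$ outside $B(y,t/10)$. The function $M_\Omega f$ vanishes outside $B(y,d(y)/4)$, and it satisfies
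\[
M_\Omega f(x)\lesssim\min(t^{-n},|x-y|^{-n}).
\]

\emph{Case $p<1$.} Here $\|f\|_{\hpo}\lesssim d(y)^\alpha$ uniformly in $t$. Letting $t\to0$ we get $\int_\Omega|\nabla_x^2G(x,y)|^p\,dx\lesssim d(y)^{\alpha p}$. By Lemma \ref{sum},
\[
\sum_{j\ge1}\big(2^{j\alpha}\theta(y,2^jd(y))\big)^p\le C,\qquad y\in\Omega.
\]
Choose $J$ with $C/J\le(\frac124^{-\alpha})^p$. For each $y$, one of the first $J$ terms is at most $C/J$. So Proposition \ref{iterate} applies with $a=\alpha$ and $c=\frac12$, and it gives \eqref{decay}.

\medskip
\emph{Case $p\ge1$.} Given $\xi\in\Sigma$ and a small $r$, let $y=x_{\xi,R}$ with $R=2\Lambda C_1r$, and take $t=d(y)/2$. Then $2C_1r\le d(y)\lesssim r$, the support of $f$ misses $B(\xi,C_1r)$, and $\|f\|_{\hpo}\lesssim r^{n/p-n}$. Let $\kappa=0$ if $p=1$, and let $0<\kappa<1/p'$ if $p>1$. By the Ahlfors regularity of $\Sigma$, the norm of $(r/d)^\kappa$ in $L^{p'}(\Omega\cap B(\xi,C_1r))$ is $\lesssim r^{n/p'}$. Lemma \ref{lower}, H\"older's inequality and \eqref{weak} now give
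\[
\int_{\Sigma(\xi,r)}J_r^\kappa\,d\omega^y\lesssim r^{n/p-n}\,r^{n/p'}=1 .
\]
On the other hand, $\omega^y(\Sigma(\xi,r))\gtrsim1$ by Theorem \ref{ainfty}(a) and Harnack's inequality. Thus \eqref{omegac} holds for this $y$. Proposition \ref{transfer} yields \eqref{carleson} if $p=1$, and \eqref{power} if $p>1$.
\end{proof}

\section{Applications}

Recall that $\Omega^c$ satisfies the capacity density condition if the capacity of $\Omega^c\cap\overline B(\xi,r)$ relative to $B(\xi,2r)$ is $\gtrsim r^{n-2}$ for all $\xi\in\partial\Omega$ and $r>0$. This is known to be equivalent to $\gamma(\Omega)>0$; see Ancona \cite{An} and Aikawa \cite{Ai}. Combining this with Theorems \ref{ext} and \ref{main} and Proposition \ref{iterate}, we obtain the following.

\begin{corollary}
The exponents $p<1$ for which $\Omega$ is an $H^p$ regularity domain form the open interval $\big(\frac n{n+\gamma(\Omega)},1\big)$. This interval is nonempty if and only if $\Omega^c$ satisfies the capacity density condition. In particular, it is nonempty for every $H^1$ extension domain. For $p$ in this interval, $\nabla^2G$ is also bounded on the restriction space $\hprn|_\Omega$.
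\end{corollary}

Thus the Dirichlet theorem of Mayboroda and Mitrea holds, for example, on domains with slits or with fractal boundaries. In some cases the interval can be given explicitly.

\begin{corollary}
Every simply connected domain $\Omega\subsetneq\mathbb R^2$ is an $H^p$ regularity domain for $\frac45<p<1$, and for the slit disk no other $p<1$ is allowed. Convex domains and bounded $C^1$ domains in $\rn$ are regularity domains for $\frac n{n+1}<p<1$.
\end{corollary}

\begin{proof}
In a simply connected plane domain, Beurling's estimate \cite{GM} gives $\theta(y,R)\lesssim(d(y)/R)^{1/2}$. Near the tip of a slit the exponent $\frac12$ is attained. Since $2(\frac1p-1)<\frac12$ exactly when $p>\frac45$, the first statement follows.

For a convex domain, comparison with a half-space gives $\gamma(\Omega)=1$. Let $\Omega$ be a bounded $C^1$ domain, fix $a<1$, and take $k$ large. If $d(y)$ is small enough, then $\Omega\cap B(y,2^kd(y))$ lies in a half-space whose boundary is at distance $2d(y)$ from $y$. So $\theta(y,2^kd(y))\le C2^{-k}\le\frac122^{-(k+2)a}$. For the remaining $y$ we have $\theta(y,2^jd(y))=0$ for a fixed large $j$. Proposition \ref{iterate} gives $\gamma(\Omega)>a$.
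\end{proof}

The convex and $C^1$ cases recover known results \cite{DHMMY,MM}. Our last corollary covers convex, semiconvex and polyhedral Lipschitz domains at once, and it allows reentrant edges.

\begin{corollary}
Let $\Omega$ be a bounded Lipschitz domain whose boundary is locally the graph of a difference of two convex functions. Then $\Omega$ is a regularity domain for $H^1$, and for $L^p$ when $p>1$ is close enough to $1$. On the other hand, there is a bounded $C^1$ domain in the plane which is a regularity domain for $H^1$ but not for any $L^p$ with $1<p<\infty$.
\end{corollary}

\begin{proof}
If $g$ is convex and Lipschitz on a ball in $\mathbb R^{n-1}$, then $\nabla^2g$ is a measure with $|\nabla^2g|\lesssim\Delta g$. Hence $|\nabla^2g|(B')\lesssim r^{n-2}$ for balls $B'$ of radius $r$ well inside its domain, and the same holds for a difference of two such functions. At a point $\zeta=(\zeta',g(\zeta'))$ of the graph, the Poincar\'e inequality gives $\beta(\zeta,s)\lesssim s^{2-n}|\nabla^2g|(B'(\zeta',s))$, where $B'(\zeta',s)$ is the ball in $\mathbb R^{n-1}$. Integrating in $\zeta$, we obtain \eqref{power} with $\varepsilon=1$, and hence also \eqref{carleson}. The second statement follows from the example in Section 3.
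\end{proof}

\end{document}
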